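\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label={\rm (\roman*)}, leftmargin=*}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{assumption}[proposition]{Assumption}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\newcommand{\A}{\mathbb{A}}
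\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The congruence subgroup property in type $E_6$]{Extremal geometries, cubic tori and the congruence subgroup property in type $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $S$-arithmetic subgroups of anisotropic groups of type $E_6$ through the extremal geometry that their Lie algebras acquire over a quadratic extension. We prove Serre's congruence subgroup conjecture for:
(1) all simply connected groups of type $E_6$ over number fields;
(2) a class of anisotropic groups of type $A_5$ with real form $\SL_3(\HH)$.

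Galleries in the extremal geometry enter through a new criterion for the centrality of the congruence kernel, which is not specific to type $E_6$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be an absolutely almost simple, simply connected group over a number field $K$, and let $S$ be a finite set of places containing the archimedean ones. The \emph{congruence kernel} $C^S(G)$ measures the failure of finite index subgroups of $G(\OO_S)$ to be congruence subgroups. Serre \cite{Ser70} conjectured that it is finite when $\rk_S G=\sum_{v\in S}\rk_{K_v}G$ is at least $2$ and $G$ is isotropic at the finite places in $S$, and that it is infinite when $\rk_SG=1$. By the work of Gopal Prasad and Andrei Rapinchuk on the metaplectic kernel \cite{PR96}, the first assertion comes down to showing that $C^S(G)$ is \emph{central} in the arithmetic completion of $G(K)$.

For isotropic groups, centrality is due to M.~S.~Raghunathan \cite{Rag76,Rag86}. Anisotropic groups have no rational unipotent elements, and there the progress has come type by type. Martin Kneser \cite{Kne79} treated spin groups. Rapinchuk and George Tomanov extended his method to further classical groups, and Rapinchuk settled the types $G_2$, $F_4$, $E_7$ and $E_8$; see \cite{Tom89,Rap92} and the survey \cite{PR10}. The anisotropic groups of type $E_6$ have remained open. For instance, their congruence subgroup property is a hypothesis in the recent work of Du, Hao and Zhu \cite{DHZ26}. Two results from 2026 deal with \emph{infinite} sets $S$, in all types: the proof of the Margulis--Platonov conjecture \cite{OAI26}, and Rapinchuk's theorem on sets of positive density \cite{Rap26}. Both are preprints at the time of writing, and we rely on both.

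\medskip

Our starting point is an idea of Tom De Medts and Jeroen Meulewaeter \cite{DM24}. They analyze a Lie algebra by passing to a quadratic extension over which its \emph{extremal geometry}, in the sense of Arjeh Cohen and G\'abor Ivanyos \cite{CI06}, contains lines, and then applying Galois descent. When there are lines, two of the $5$-gradings defined by hyperbolic pairs of extremal points intersect in a $G_2$-grading.

We apply this to an anisotropic group $G$ of type $E_6$, whose Lie algebra has no extremal elements at all. Over a suitable quadratic extension $E$, the geometry has lines, and \emph{every} point forms a hyperbolic pair with its conjugate. Every point-line flag $(y,\ell)$ then gives a $G_2$-grading, from which four subgroups descend to $K$:
\[
\begin{array}{lccc}
 & A_y & \subset & \Sigma_\ell\\
\text{of type} & A_1 && A_2
\end{array}
\qquad\text{and}\qquad
\begin{array}{ccc}
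M_y & \supset & H_\ell\\
A_5 && A_2\times A_2 .
\end{array}
\]
A gallery from a flag to one of its $G(K)$-translates thus gives a chain of $K$-subgroups. Intersections of a parabolic subgroup with its conjugate were used earlier by Weisfeiler and Chernousov; see \cite[Chapter 9]{PlR94}. What we add is that the galleries can be chosen of bounded length and almost constant at two given places. This is what the following criterion requires.

Write $\pi\colon\wh G\to G(\A_S)$ for the map from the arithmetic completion to the congruence completion; its kernel is $C^S(G)$. A \emph{lifted pair} over $(a,b)$ is a pair of \emph{commuting} elements $\alpha,\beta\in\wh G$ with $\pi(\alpha)=a$ and $\pi(\beta)=b$. Two lifted pairs are \emph{adjacent} if they have the same first entry or the same second entry.

\begin{maintheorem}\label{main:A}
Assume that $G$ is isotropic at all finite places and that $\rk_SG>0$. Let $X$ and $Y$ be non-trivial semisimple $K$-subgroups and let $n\geq1$. Assume that for all distinct $v,w\notin S$ at which $G$, $X$ and $Y$ split, and all unipotent $a\in X(K_w)$ and $b\in Y(K_v)$, some lifted pair over $(a,b)$ is at distance at most $n$ from each of its $C^S(G)$-conjugates. Then $C^S(G)$ is central.
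\end{maintheorem}

The use of commuting lifts goes back to Raghunathan. The closest earlier criterion is \cite[Theorem A]{PR16}, which asks for commuting lifts of all the groups $G(K_v)$ that generate a dense subgroup.

Theorem~\ref{main:A} handles all local forms except the real form $E_{6(-26)}$. For this form $A_y$ and $\Sigma_\ell$ are always compact, and we first have to treat $M_y$.

\begin{maintheorem}\label{main:B}
Let $B$ be a central simple algebra of degree $6$ over a quadratic \'etale $K$-algebra, with a unitary involution $\tau$ such that $M=\SU(B,\tau)$ is $K$-anisotropic. Assume that:
\begin{enumerate}
\item $M$ is isotropic at all finite places, and $M(K_{v_0})\cong\SL_3(\HH)$ for a real place $v_0$;
\item there is an $e\in B$ of reduced trace $0$ with $\tau(e)=-e$ and $e^2=d\in K^\times$.
\end{enumerate}
Then $C^S(M)$ is central.
\end{maintheorem}

As in Serre's treatment of $\SL_2$, the proof uses a unit of infinite order. Here the unit belongs to a cubic torus that varies. If $C^S(M)$ were not central, then for most of these tori the units would be squares modulo many primes, and we exclude this by counting.

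\begin{maintheorem}\label{main:C}
Let $G$ be a simply connected group of type $E_6$ over a number field $K$, and assume that $\rk_SG>0$. Then $C^S(G)$ is central and finite.

If $G$ is $K$-anisotropic, then $|C^S(G)|\leq2$. If $S$ contains a finite place, or a real place at which $G$ is $E_{6(6)}$, $E_{6(2)}$ or $E_{6(-14)}$, then $C^S(G)=1$.
\end{maintheorem}

No local form of $E_6$ has rank $1$, so this is the whole of Serre's conjecture in type $E_6$ over number fields. In particular, the hypothesis in \cite{DHZ26} holds. We prove Theorem~\ref{main:A} in Section~\ref{se:lifts} and combine it with the extremal geometry in Sections~\ref{se:geom} and~\ref{se:soft}. Theorems~\ref{main:B} and~\ref{main:C} are proved in Section~\ref{se:hard}.

\section{Preliminaries}\label{se:prelim}

Throughout, $K$ is a number field with ring of integers $\OO$ and adele ring $\A$. We write $\A_S$ for the adeles without components in $S$, and $K_\infty=K\otimes_{\mathbb Q}\RR$. Weak and strong approximation for simply connected groups \cite[Chapter 7]{PlR94} are used freely.

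\subsection{The congruence kernel}

\begin{assumption}\label{ass:G}
In Sections~\ref{se:prelim} and~\ref{se:lifts}, $G$ is absolutely almost simple, simply connected and isotropic at all finite places, and $\rk_SG>0$.
\end{assumption}

Completing $G(K)$ with respect to the finite index subgroups of $G(\OO_S)$ gives an exact sequence
\[ 1\to C\to\wh G\xrightarrow{\ \pi\ }G(\A_S)\to1 . \]
The group $C=C^S(G)$ is profinite, so $\pi$ is proper. The same definition applies to infinite $S$. Let $C_0$ be the closure of $[C,\wh G]$.

\begin{theorem}\label{th:known}
\begin{enumerate}
\item\label{kn:MP} {\rm\cite{OAI26}} The group $G(K)$ has no proper non-central normal subgroups. In particular, it is perfect.
\item\label{kn:meta} {\rm\cite{PR96}, \cite[\S\S3--4]{PR10}} The group $C/C_0$ is finite, of order at most the number of roots of unity in $K$. It is trivial if $S$ contains a finite place, or a real place $v$ for which $G(K_v)$ is not topologically simply connected.
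\item\label{kn:dens} {\rm\cite{Rap26}, together with \ref{kn:MP}.} Let $K_1/K$ be a finite Galois extension splitting $G$, and let $\cP$ be a set of places of positive Dirichlet density that split completely in $K_1$. Then $C^{S\cup\cP}(G)=1$.
\item\label{kn:old} {\rm\cite{Rag76,Rag86,Rap92}} If $\rk_SG\geq2$, and $G$ is $K$-isotropic or of type $G_2$, then $C$ is central.
\item\label{kn:loc} {\rm\cite[\S7.2]{PlR94}, \cite{Pra82}} For finite $v$, the group $G(K_v)$ is perfect and its proper open subgroups are compact.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{le:univ}
\begin{enumerate}
\item\label{un:1} Let $S$ be finite or infinite. Let $G'$ be a locally compact extension of $G(\A_S)$ by a profinite group $C'$, split over $G(K)$, in which $G(K)$ is dense. Then there is a surjection $\wh G\to G'$ mapping $C^S(G)$ onto $C'$.
\item\label{un:2} If $C^S(G)$ is central, then so is $C^{S'}(G)$ for every finite $S'\supseteq S$.
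\end{enumerate}
\end{lemma}
\begin{proof}
(i) The preimage of $\prod_{v\notin S}G(\OO_v)$ in $G'$ is a profinite group in which $G(\OO_S)$ is dense. It is therefore a quotient of the profinite completion of $G(\OO_S)$, and the claim follows.

(ii) Let $G_1=\prod_{v\in S'\setminus S}G(K_v)$. By strong approximation and Theorem~\ref{th:known}\ref{kn:loc}, every finite index subgroup of $G(\OO_{S'})$ is dense in $G_1$. Hence (i) applies to the product of $G_1$ with the $S'$-arithmetic completion.
\end{proof}

\subsection{Simple quotients}

\begin{notation}
Let $m=|C/C_0|$ and $\wt G=\wh G/C_0$, a finite central extension of $G(\A_S)$. For $v\notin S$, let $\wt G_v$ be the commutator subgroup of the preimage of $G(K_v)$ in $\wt G$. This is a perfect closed normal subgroup mapping onto $G(K_v)$. Being perfect, it centralizes the preimage of $G(\A_{S\cup\{v\}})$. Its proper open subgroups are compact.

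A unipotent $u\in G(K_v)$ has a \emph{canonical lift} $\tilde u\in\wt G_v$, namely the $m$-th power of any lift of $u^{1/m}$. The map $u\mapsto\tilde u$ commutes with conjugation, and it is a continuous homomorphism on every commutative unipotent subgroup.
\end{notation}

\begin{definition}
A \emph{simple quotient} is a continuous surjection $\varphi\colon C_0\to F$ onto a finite simple group. If $F=\FF_p$, we view $\varphi$ as a vector in $\Hom(C_0,\FF_p)$. If $F$ is non-abelian, we identify simple quotients with the same kernel. In both cases $\wt G$ acts on the simple quotients with open stabilizers. We say that $v$ \emph{moves} $\varphi$ if $\wt G_v$ does not fix $\varphi$. The stabilizer of $\varphi$ in $\wt G_v$ is then compact.
\end{definition}

Simple quotients exist precisely when $C$ is not central.

\begin{proposition}\label{pr:move}
Let $\varphi$ be a simple quotient and let $K_1/K$ be a finite Galois extension splitting $G$. The set of places that split completely in $K_1$ and move $\varphi$ does not have Dirichlet density $0$.
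\end{proposition}
\begin{proof}
Otherwise there is a set $\cP$ as in Theorem~\ref{th:known}\ref{kn:dens}, disjoint from $S$, none of whose elements moves $\varphi$. The closed subgroup $\wt G_\cP$ generated by the $\wt G_v$ with $v\in\cP$ is normal, so it fixes all conjugates of $\varphi$. Let $D$ be the intersection of their kernels, and put $G'=\wh G/D$ and $W=C_0/D$. Then $W$ is not central in $G'$. Indeed, otherwise $C/D$ would lie in the second center of the topologically perfect group $G'$, hence in its center, forcing $W=1$.

Let $Z$ be the centralizer of $W$ in the preimage of $\wt G_\cP$ in $G'$. We claim that $Z$ maps onto $\wt G_\cP$. This is clear if $F$ is abelian. If not, then $W$ is a direct product of copies of $F$. The $\wt G_v$ have no non-trivial finite continuous quotients, so each element of the preimage induces an inner automorphism on every factor. It thus acts as an element of $W$, proving the claim.

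The closure $Z'$ of $[Z,Z]$ is therefore a normal subgroup of $G'$ mapping onto $\wt G_\cP$. If $g\in G'$ lies over $G(\A_{S\cup\cP})$, then $z\mapsto[g,z]$ is a homomorphism from $Z$ to the abelian group $Z\cap W$, so $g$ centralizes $Z'$. These elements $g$ generate $G'$ together with $Z$. Hence $Z'\cap W$ is central in $G'$, and $W\not\leq Z'$. So $G'/Z'$ is an extension of $G(\A_{S\cup\cP})$ by a non-trivial profinite group. This contradicts Lemma~\ref{le:univ}\ref{un:1} and Theorem~\ref{th:known}\ref{kn:dens}.
\end{proof}

\subsection{Homogeneous spaces and boxes}

\begin{theorem}\label{th:hom}
Let $\mathcal Y$ be a homogeneous space of a simply connected semisimple $K$-group $\mathbf H$.
\begin{enumerate}
\item\label{hom:ss} {\rm\cite[\S7]{Bor93}} If the geometric stabilizer is connected and semisimple, and $\mathcal Y(K_\infty)\neq\emptyset$, then $\mathcal Y(K)\neq\emptyset$.
\item\label{hom:tor} {\rm\cite{Bor96,BD13}} Assume that the geometric stabilizer is a torus whose character module $\Lambda$ satisfies $H^1(K,\Lambda)=0$, and that no $K$-simple factor of $\mathbf H$ is compact over $K_\infty$. Then $\mathcal Y(K)$ meets every non-empty open $\mathbf H(K_\infty)$-stable subset of $\mathcal Y(\A)$.
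\end{enumerate}
\end{theorem}

In (ii), the cited results say that the Brauer--Manin obstruction is the only obstruction to the existence of a rational point and to strong approximation. It vanishes because $H^1(K,\Lambda)=0$.

A \emph{box} is a compact subset of $\A$ with non-empty interior that is a product of discs. There is a constant $c_K$, depending only on $K$, such that a box of volume $\mu$ contains at most $c_K(\mu+1)$ elements of $K$, and at least $\mu/c_K$ if $\mu\geq c_K$. A box centered at $0$ contains at most $c_K\mu$ non-zero elements. See \cite[Chapters V and VII]{Lan94}.

\section{Commuting lifts}\label{se:lifts}

In this section we prove the criterion. The point is that lifted pairs are complements of coprime order, so they are all conjugate.

\begin{proof}[Proof of Theorem~\ref{main:A}]
Suppose that there is a simple quotient $\varphi\colon C_0\to F$. We choose the places $w\neq v$ below by Proposition~\ref{pr:move}, such that they split $G$, $X$ and $Y$ and their residue characteristics $p_w$ and $p_v$ do not divide $m|F|$.

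Assume first that $F$ is abelian. Choose $w$ moving $\varphi$. The stabilizer of $\varphi$ in $\wt G_w$ is compact, so $\varphi_1=(\tilde a-1)\varphi\neq0$ for some unipotent $a\in X(K_w)$. Next, choose $v$ moving $\varphi_1$ and a unipotent $b\in Y(K_v)$ with $(\tilde b-1)\varphi_1\neq0$. Replace $\varphi$ by this vector. If $F$ is non-abelian, choose $w$ and $v$ moving $\varphi$. Take $a$ and $b$ so far out in one-parameter unipotent subgroups that none of $\tilde a^i,\tilde b^i$ with $1\leq i\leq n$ fixes $\varphi$.

In both cases, let $\Delta$ be the closure of $\langle\tilde a,\tilde b\rangle$. It is an abelian profinite group of order prime to $|F|$. Let $D$ be the intersection of the kernels of the finitely many $\Delta$-conjugates of $\varphi$, and put $W=C_0/D$. The preimage of $\Delta$ in $\wh G$, taken modulo $D$, is an extension $\Delta'$ of $\Delta$ by $W$.

In every lifted pair over $(a,b)$, replace the first entry by its pro-$p_w$ part and the second by its pro-$p_v$ part. This is compatible with adjacency and with conjugation by $C$, and the new entries lie over $\tilde a$ and $\tilde b$. Each pair now topologically generates a complement of $W$ in $\Delta'$. By the Schur--Zassenhaus theorem, the images in $\Delta'$ of all these pairs are conjugate under $W$.

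Let $(\alpha,\beta)$ be the image of the pair in the hypothesis, and let $c\in W$. A path to its $c$-conjugate consists of the conjugates of $(\alpha,\beta)$ by elements $1=c_0,c_1,\dots,c_n=c$ of $W$. By adjacency, each $c_i^{-1}c_{i+1}$ lies in one of the centralizers $W^\alpha$, $W^\beta$. Hence
\[ |W|\leq\max(|W^\alpha|,|W^\beta|)^n . \]
If $F$ is abelian, then $\tilde a-1$ and $\tilde b-1$ are bijective on the semisimple $\Delta$-module generated by $\varphi$. This module is dual to $W$, so $W^\alpha=W^\beta=1$. If $F$ is non-abelian, then $\alpha$ and $\beta$ permute the simple factors of $W$ with all orbits of length greater than $n$, so $|W^\alpha|,|W^\beta|<|W|^{1/n}$. In both cases we have a contradiction.
\end{proof}

We now describe our source of lifted pairs.

\begin{definition}
A simply connected semisimple $K$-subgroup $X\leq G$ is \emph{$S$-isotropic} if each of its $K$-simple factors has positive $S$-rank. In this case the closure $\wh X$ of $X(K)$ in $\wh G$ maps onto $X(\A_S)$. For $v\notin S$, let $X^{(v)}$ be the commutator subgroup of $\wh X\cap\pi^{-1}(X(K_v))$. If $X$ splits at $v$, then $\pi(X^{(v)})=X(K_v)$.

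Two $S$-isotropic subgroups are \emph{compatible} if they commute, or if they lie in an absolutely almost simple, simply connected $K$-subgroup $Z$ for which $C^S(Z)$ is central.
\end{definition}

\begin{lemma}\label{le:comm}
If $X$ and $Y$ are compatible and $v\neq w$, then $X^{(w)}$ and $Y^{(v)}$ commute.
\end{lemma}
\begin{proof}
This is clear if $X$ and $Y$ commute. Otherwise, $\wh Z$ is the image of the arithmetic completion of $Z(K)$, so $\wh Z\cap C$ is central in $\wh Z$. For $g\in Y^{(v)}$, the map $x\mapsto[x,g]$ is then a homomorphism from $\wh X\cap\pi^{-1}(X(K_w))$ to $\wh Z\cap C$, and it kills commutators.
\end{proof}

\section{Subgroups from extremal elements}\label{se:geom}

\begin{assumption}\label{ass:E}
In Sections~\ref{se:geom} and~\ref{se:soft}, $G$ is simply connected and $K$-anisotropic of type $E_6$, with $\rk_SG>0$. Let $K'$ be the quadratic \'etale algebra describing the Galois action on its Dynkin diagram. Let $E/K$ be a quadratic field extension such that $G$ is quasi-split at every real place that splits in $E$. A bar denotes conjugation over $K$.
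\end{assumption}

The extremal points of $\operatorname{Lie}(G)\otimes E$ are the one-dimensional subspaces spanned by long root elements. The extremal lines are the two-dimensional subspaces all of whose points are extremal. Their stabilizers are the maximal parabolic $E$-subgroups attached to the nodes $\alpha_2$ and $\alpha_4$, respectively, in Bourbaki's numbering.

By the local classification \cite{Tit66}, such parabolic subgroups exist over every completion of $E$. (The same classification shows that $G$ satisfies Assumption~\ref{ass:G}.) By the Hasse principle for flag varieties \cite{Har68}, they exist over $E$. So the extremal geometry over $E$ contains lines, and $G(E)$ is transitive on its point-line flags. The same argument over $K$ shows that $K$ has a real place.

\begin{proposition}\label{pr:descent}
Every flag $(y,\ell)$ is opposite to its conjugate. It determines simply connected $K$-subgroups $A_y\leq\Sigma_\ell$ and $H_\ell\leq M_y$, of types $A_1$, $A_2$, $A_2\times A_2$ and $A_5$. Each depends only on its index, and does so $G(K)$-equivariantly. Moreover:
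\begin{enumerate}
\item\label{de:split} $A_y$ and $\Sigma_\ell$ split over $E$, and they commute with $M_y$ and $H_\ell$, respectively.
\item\label{de:e} $M_y=\SU(B,\tau)$, where $B$ has center $K'$. There is an $e\in B$ as in Theorem~\ref{main:B}, with $E=K(\sqrt d)$, such that $H_\ell$ is the derived group of the centralizer of $e$. If $E\not\cong K'$, then $H_\ell$ is $K$-simple.
\item\label{de:open} For each place $v$, the orbit map of $(y,\ell)$ from $G(K_v)$ to the set of flags over $E\otimes K_v$ is open.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P$ be any parabolic $E$-subgroup. The group $P\cap\bar P$ is defined over $K$, so it is reductive, since $G$ is anisotropic. Looking at the roots of a maximal torus in it, we see that $\bar P$ meets the unipotent radical of $P$ trivially. As $\dim\bar P=\dim P$, the two are opposite. This gives the first claim. It also gives (iii), since opposite pairs form an open $G$-orbit.

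In particular, $(y,\bar y)$ is a hyperbolic pair. The flag and its conjugate lie in an ordinary hexagon, which gives the $G_2$-grading of \cite[Theorem B]{DM24}. Conjugation reverses this grading. Let $A_y$ be generated by the root groups of $y$ and $\bar y$, and let $\Sigma_\ell$ be generated by those of the points of $\ell$ and $\bar\ell$. Let $M_y$ be the derived group of the stabilizer of $(y,\bar y)$. The stabilizer of $(\ell,\bar\ell)$ has type $A_1\times A_2\times A_2$; let $H_\ell$ be the product of its two factors of type $A_2$. All four groups are stable under conjugation. The inclusions and (i) can be read off from the extended Dynkin diagram.

The $27$-dimensional representation restricts to $A_y\times M_y$ as
\begin{equation}\label{eq:27}
(2\otimes6)\oplus(1\otimes15),
\end{equation}
so $M_y=\SU(B,\tau)$ where $B$ has center $K'$. The stabilizer of $(\ell,\bar\ell)$ in $M_y$ is $H_\ell$ times a one-dimensional torus, which is anisotropic over $K$ and split over $E$. The Lie algebra of this torus is spanned by an element $e$ with eigenvalues $\pm\sqrt d$, each of multiplicity $3$. Finally, $H_\ell$ is a Weil restriction from the algebra of $\tau$-fixed elements of $K'[e]\cong K'\otimes E$, and this algebra is a field if $E\not\cong K'$.
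\end{proof}

\begin{notation}
Fix a flag $\Phi=(y_0,\ell_0)$, and let $P$ and $P'$ be the stabilizers of $y_0$ and $\ell_0$. For a finite set $V$ of places of $K$, write $E_V=\prod_{v\in V}E\otimes K_v$.
\end{notation}

The next lemma joins nearby flags by a short gallery that stays nearby.

\begin{lemma}\label{le:gallery}
There is an $n_0$ with the following property. For every $V$ and every neighborhood $\mathcal N$ of $1$ in $G(E_V)$, each element of $G(E)$ close enough to $1$ in $G(E_V)$ is a product of $n_0$ elements of $(P(E)\cup P'(E))\cap\mathcal N$.
\end{lemma}
\begin{proof}
Let $U$ be the unipotent radical of $\bar P\cap\bar P'$. Using the open cell $U\cdot(P\cap P')$, it suffices to treat elements of $U(E)$. The Lie algebra of $U$ is the sum of the negative pieces of the $G_2$-grading. It is generated by the two simple pieces, which are the Lie algebras of $U\cap P$ and $U\cap P'$. So for every commutative $E$-algebra, the nilpotent group of points of $U$ is generated by the points of these two subgroups. Applying this to the universal point, we get $E$-morphisms $u_1,\dots,u_r$ from $U$ to $U\cap P$ or $U\cap P'$ with $u=u_1(u)\dotsm u_r(u)$.

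Let $\mathcal K$ be a compact neighborhood of $1$ in $U(E_V)$. Let $\lambda$ be a cocharacter of the grading torus with positive weights on $U$. If $t\in E^\times$ is small enough at $V$, then $\lambda(t)$ conjugates every $u_i(\mathcal K)$ into $\mathcal N$. Hence each element of $U(E)\cap\lambda(t)\mathcal K\lambda(t)^{-1}$ is a product of $r$ factors as required.
\end{proof}

\begin{proposition}\label{pr:crit}
Let $(X,Y)$ be one of $(A,H)$, $(A,\Sigma)$ and $(M,H)$. Call a flag $(y,\ell)$ \emph{good} if $X_y$ and $Y_\ell$ are $S$-isotropic and compatible. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item all flags are good;
\item there is a real place $v_0$, not split in $E$, such that $M_{y_0}(K_{v_0})$ is non-compact and all flags over $E$ in the orbit $G(K_{v_0})\Phi$ are good.
\end{enumerate}
Then $C^S(G)$ is central.
\end{proposition}
\begin{proof}
We verify the hypothesis of Theorem~\ref{main:A} for $X_{y_0}$ and $Y_{\ell_0}$. Fix $v,w,a,b$ as in that theorem. Choose $\alpha\in X_{y_0}^{(w)}$ over $a$ and $\beta\in Y_{\ell_0}^{(v)}$ over $b$. Let $c\in C$, and let $\gamma$ run through a sequence in $G(K)$ converging to $c$. Then $\gamma\to1$ at $v$ and $w$.

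We claim that there are $1=g_0,g_1,\dots,g_n=\gamma$ in $G(E)$ such that $g_i^{-1}g_{i+1}\in P(E)\cup P'(E)$, all flags $g_i\Phi$ are good, and $g_i\to1$ at $v$ and $w$. Here $n$ is independent of $v$, $w$ and $\gamma$. In case (a), this is Lemma~\ref{le:gallery}.

In case (b), write $K_{v_0}=\RR$, and let $\mathcal L$ be the union of $(P\cap\bar P)(\RR)$ and $(P'\cap\bar P')(\RR)$. The Lie algebras of these two groups generate that of $G$. Since $G(\RR)$ is connected, every compact subset of it lies in a power of $\mathcal L$. Moreover, $\mathcal L$ contains a non-trivial split torus of $M_{y_0}$, and its conjugates under the relative Weyl group generate a maximal split torus of $G$. The Cartan decomposition now gives $G(\RR)=\mathcal L^r$ for some $r$.

Write $\gamma=l_1\dotsm l_r$ with $l_i\in\mathcal L$. As varieties, $P$ and $P'$ are products of a simply connected group and a rational variety, so they have weak approximation. Choose $p_i\in P(E)\cup P'(E)$ close to $l_i$ at $v_0$ and close to $1$ at $v$ and $w$, and apply Lemma~\ref{le:gallery} to $(p_1\dotsm p_r)^{-1}\gamma$. At $v_0$, the first $r$ partial products are as close to $G(\RR)$ as we like. The others lie in $\gamma\mathcal N$, for a small neighborhood $\mathcal N$ of $1$ independent of $\gamma$. Since $G(\RR)\Phi$ is open, the claim follows.

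Write $g_i\Phi=(y_i,\ell_i)$. By Proposition~\ref{pr:descent}\ref{de:open}, at each of $v$ and $w$ this flag is the image of $\Phi$ under an element of $G(K_v)$ or $G(K_w)$ tending to $1$. So we can choose $\alpha_i\in X_{y_i}^{(w)}$ and $\beta_i\in Y_{\ell_i}^{(v)}$ with $\pi(\alpha_i)\to a$ and $\pi(\beta_i)\to b$. We take $(\alpha,\beta)$ for $i=0$ and its $\gamma$-conjugate for $i=n$.

By Lemma~\ref{le:comm}, $\alpha_i$ commutes with $\beta_i$. Consecutive flags share their point or their line. In the first case $\alpha_i$ commutes with $\beta_{i+1}$, and in the second case $\alpha_{i+1}$ commutes with $\beta_i$. Since $\pi$ is proper, all $\alpha_i$ and $\beta_i$ converge along a subsequence. The limits give a path of length at most $2n$ from $(\alpha,\beta)$ to its $c$-conjugate.
\end{proof}

\section{Local forms with extremal elements --- applying the criterion}\label{se:soft}

We now choose $E$ according to a place $v_0\in S$ at which $G$ is isotropic. In each case, $E$ is complex at all real places other than $v_0$.

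\begin{proposition}\label{pr:qs}
If $G$ is quasi-split at some $v_0\in S$, then $C^S(G)$ is central.
\end{proposition}
\begin{proof}
Let $E$ split at $v_0$. Then $A_y$ splits at $v_0$. The group $H_\ell$ is quasi-split there, being normal in a Levi subgroup of a quasi-split group. As $A_y$ and $H_\ell$ commute, all flags are good for $(A,H)$, and Proposition~\ref{pr:crit} applies.
\end{proof}

\begin{proposition}\label{pr:14}
If $G$ is $E_{6(-14)}$ at a real place $v_0$, then $C^S(G)$ is central.
\end{proposition}
\begin{proof}
Let $E\not\cong K'$ be totally imaginary. The real group $G$ has rank $2$ and has a parabolic subgroup of type $\alpha_2$, so it contains a long root subgroup $\SL_2(\RR)$. Let $y$ be a non-real extremal point in the complexified Lie algebra of this subgroup. For a general complex line $\ell$ through $y$, the flag $(y,\ell)$ is opposite to its conjugate. So its orbit is open, and the groups of Proposition~\ref{pr:descent} are defined over $\RR$.

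Here $A_y$ is split and $M_y$ has real rank $1$. The group $H_\ell$ is non-compact, because the only non-compact real form of $A_5$ in which the centralizer of $e$ can be compact is $\SU(3,3)$. By weak approximation, we can choose the flag $\Phi$ over $E$ in the orbit of $(y,\ell)$. By Proposition~\ref{pr:descent}\ref{de:e}, all flags over $E$ in this orbit are good for $(A,H)$. So Proposition~\ref{pr:crit}(b) applies.
\end{proof}

\begin{proposition}\label{pr:fin}
If $G(K_\infty)$ is compact, then $C^S(G)$ is central.
\end{proposition}
\begin{proof}
Now $S$ contains a finite place $v_0$. Let $E$ be totally imaginary and split at $v_0$. Then $A_y\leq\Sigma_\ell$ are $S$-isotropic. Every group of type $G_2$ splits at $v_0$. By Theorem~\ref{th:known}\ref{kn:old} and Proposition~\ref{pr:crit}, it therefore suffices to show that each $\Sigma_\ell$ lies in a $K$-subgroup of type $G_2$.

Since $\Sigma_\ell$ is anisotropic and splits over $E$, it is the special unitary group of a hermitian form on $E^3$, which we scale to have determinant $1$. So $\Sigma_\ell$ embeds in the automorphism group $J$ of the corresponding octonion algebra $E\oplus E^3$, and $J(K_\infty)$ is compact. Let $\mathcal Y$ be the variety of homomorphisms $J\to G$ extending the inclusion of $\Sigma_\ell$.

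Over $\bar K$, there is one conjugacy class of embeddings of $G_2$ in $E_6$ that preserve long root subgroups, and their centralizer is $\SL_3$. The centralizer of $\Sigma_\ell$ is $H_\ell$. Thus $\mathcal Y$ is homogeneous under $H_\ell$, with geometric stabilizer $\SL_3$. It has points over $K_\infty$: the compact $G_2$ embeds in this way in the compact $E_6$, and homomorphisms between compact groups are conjugate as soon as their complexifications are. Now Theorem~\ref{th:hom}\ref{hom:ss} gives $\mathcal Y(K)\neq\emptyset$.
\end{proof}

\section{The form $E_{6(-26)}$ --- counting units of cubic tori}\label{se:hard}

In this section we prove Theorem~\ref{main:B}, and then deduce the last case of Theorem~\ref{main:C}.

\begin{assumption}
Let $M$, $B$, $e$, $d$ and $v_0$ be as in Theorem~\ref{main:B}. Let $K'$ be the center of $B$ and put $E=K(\sqrt d)$. Notice that $d<0$ at $v_0$. By Lemma~\ref{le:univ}\ref{un:2}, we may assume that $S$ consists of the archimedean places. We apply the notation of Section~\ref{se:prelim} to $M$.
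\end{assumption}

\subsection{Invariants of a pair}

Let $H$ be the derived group of the centralizer of $e$ in $M$. It is simply connected and $K$-simple, with $H(K_{v_0})\cong\SL_3(\CC)$. The group $\mathbf H=H\times H$ acts on $M$ by left and right translations. Over $\bar K$, we identify $M$ with $\SL_6$ so that $e=\sqrt d\,\diag(1_3,-1_3)$, and we write matrices in $3\times3$ blocks.

\begin{notation}
For $\gamma\in M$, put
\[ e'=\gamma e\gamma^{-1},\qquad \beta=\frac12+\frac{ee'+e'e}{4d},\qquad p=\gamma\diag(1_3,0)\gamma^{-1}. \]
The element $\beta$ is $\tau$-symmetric and commutes with $e$ and $e'$. We have $\beta=\diag(p_{11},1-p_{22})$ and $p_{11}p_{12}=p_{12}(1-p_{22})$. So the two blocks of $\beta$ have the same characteristic polynomial $f_\gamma=x^3-\sigma(\gamma)x^2+\dotsb$, whose coefficients are $K$-regular functions of $\gamma$.

A monic cubic $f$ is \emph{generic} if it is separable and $f(0)f(1)\neq0$. We then put $L=K[x]/(f)$, and we let $T_f$ be the torus of all $\varepsilon\in L\otimes K'$ with $\varepsilon\tau(\varepsilon)=1$ and $\Nm_{L\otimes K'/K'}(\varepsilon)=1$. We call $\gamma$ generic if $f_\gamma$ is.
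\end{notation}

\begin{lemma}\label{le:inv}
There are $\nu_0,\nu_1\in E[M]$ and $c_0,c_1\in K^\times$ with $f_\gamma(i)=c_i\Nm_{E/K}(\nu_i(\gamma))$ for $i=0,1$, with the following properties. Let $\mathcal Y$ be a fiber of the $K$-morphism $\chi=(\nu_0,\nu_1,\sigma)$ from $M$ to the affine space $E\times E\times K$, and assume that the corresponding polynomial $f$ is generic.
\begin{enumerate}
\item\label{in:hom} The map $\chi$ is smooth along $\mathcal Y$, and $\mathcal Y$ is homogeneous under $\mathbf H$ with stabilizer $T_f$. For $\gamma\in\mathcal Y$, the substitution $x\mapsto\beta$ identifies $T_f$ with $H\cap\gamma H\gamma^{-1}$.
\item\label{in:loc} Let $\p$ lie outside a fixed finite set. If $\mathcal Y$ is the fiber over an $\OO_\p$-point and $\p^2\nmid f(0)f(1)$, then $\mathcal Y$ meets $M(\OO_\p)$.
\item\label{in:real} At $v_0$ we have $c_0<0<c_1$. Let $a_s=\diag(s,s^{-1},1)\in\SL_3(\HH)$, in a suitable basis, with $s\geq1$. If $f$ has, at $v_0$, a root in $(0,1)$ and two non-real roots of absolute value $\asymp s^2$, then $\mathcal Y(K_{v_0})$ meets $\Omega_0a_s\Omega_0$, for a compact set $\Omega_0$ independent of $s$ and $\mathcal Y$.
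\end{enumerate}
\end{lemma}
\begin{proof}
Jacobi's formula for the minors of $\gamma^{-1}$ gives, up to signs,
\[ f_\gamma(0)=\det\gamma_{11}\det\gamma_{22},\quad f_\gamma(1)=\det\gamma_{12}\det\gamma_{21},\quad \det p_{12}=\det\gamma_{11}\det\gamma_{12}. \]
The two block triangular parabolic subgroups $P^\pm$ are defined over $E$ and are conjugate to each other over $K$. The four functions $\det\gamma_{ij}$ define the complements of the open sets $P^\pm g P^\pm$, with $g$ in general position. By Hilbert's Theorem 90, suitable multiples $\nu_0$ of $\det\gamma_{11}$ and $\nu_1$ of $\det\gamma_{12}$ are defined over $E$. Their conjugates are multiples of $\det\gamma_{22}$ and $\det\gamma_{21}$. This gives the first claim.

(i) Where $\gamma_{11}$ and $\gamma_{12}$ are invertible, $p$ is determined by the free parameters $p_{11}\in\Mat_3$ and $p_{12}\in\mathrm{GL}_3$. The element $\gamma$ is determined by $p$ and $\det\gamma_{11}$, up to right translation by $H$. On this open set, $\chi$ is equivalent to $(\det\gamma_{11},\det p_{12},f_\gamma)$. Hence $\chi$ is smooth where $p_{11}$ is moreover a cyclic matrix, and this part of each fiber is a single orbit. The stabilizer consists of the polynomials in $\beta$ whose blocks have determinant $1$.

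(ii) The description in (i) holds modulo almost all $\p$. At most one of the four determinants vanishes modulo a prime above $\p$, so it applies, possibly after interchanging the two block rows. Thus the locus where $\beta$ has minimal polynomial $f$ is smooth over $\OO_\p$, with homogeneous special fiber. Now use Lang's theorem and Hensel's lemma.

(iii) Embed $(\CC\times\RR)\otimes\HH$ in $\Mat_3(\RR)\otimes\HH$. By the Skolem--Noether theorem, we may assume that $e$ is a multiple of $1\otimes i$. Let $z\in\CC\times(0,1)$ consist of a non-real root and the real root of $f$. Then $\gamma=\sqrt z\otimes1+\sqrt{1-z}\otimes j$ has reduced norm $1$ and $\beta=z$. In particular, $c_0<0<c_1$. This $\gamma$ lies in $(\CC\times\RR)\otimes\RR[j]\cong\CC^3$, where its coordinates have absolute values $\asymp s$, $\asymp s^{-1}$ and $1$, for a suitable choice of square roots. Finally, left and right translations by the circle group of $\RR[e]$ adjust the arguments of $\nu_0$ and $\nu_1$ independently.
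\end{proof}

\subsection{Centralizers of random commutators}

\begin{assumption}\label{ass:contra}
Until the end of the proof of Theorem~\ref{main:B}, we assume that $C=C^S(M)$ is not central.
\end{assumption}

Choose a simple quotient $\varphi\colon C_0\to F$. Choose a place $w\nmid m|F|$ that splits $E$ and $M$ and moves $\varphi$. If $F$ is abelian, replace $\varphi$ by a non-zero vector $(\tilde a-1)\varphi$ with $a\in M(K_w)$ unipotent.

\begin{lemma}\label{le:nofix}
Let $\q\neq w$. Let $\psi$ be an element of the orbit $\wt M_\q\varphi$ or, if $F$ is abelian, a non-zero element of its span. If $g\in\wt M$ fixes $\psi$, then the component of $g$ at $w$ generates a bounded group.
\end{lemma}
\begin{proof}
The place $w$ moves $\psi$. For non-abelian $F$ this is clear. For abelian $F$, it holds because $\psi$ lies in the image of $\tilde a-1$ and $\tilde a$ acts semisimply. So $g$ normalizes a compact open subgroup of $\wt M_w$, and such a subgroup has compact normalizer in $M(K_w)$.
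\end{proof}

\begin{notation}\label{not:theta}
Choose $\theta=\xi+\eta e\in M(K)$, where $\xi,\eta\in K$ and $\xi^2-d\eta^2=1$, generating an unbounded group at $w$. For $g\in\wh M$, put $t_g=\theta^{-1}g\theta g^{-1}$.

Choose a compact open subgroup $\wh U\leq\wh M$ with $\wh U\cap C=C_0$, such that $\varphi$ extends to a continuous homomorphism $\wh U\to F$ and $U=\pi(\wh U)$ is a product $\prod U_\p$. (Multiply $C_0$ by a small open normal subgroup of a compact open subgroup containing $C$, and then shrink.) Choose a compact open $U'=\prod U'_\p$ such that $t_g\in\wh U$ for all $g\in\wh U':=\pi^{-1}(U')$. Put $\Gamma=M(K)\cap U'$.

Let $V$ be a finite set of finite places containing $w$, the divisors of $6m|F|$ and the exceptions in Lemma~\ref{le:inv}\ref{in:loc}. We take it so large that outside $V$ all our data have good reduction, $\xi$, $\eta$, $d$, $c_0$, $c_1$ are units, and $U_\p=U'_\p=M(\OO_\p)$.
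\end{notation}

For generic $\gamma$, the element $t_\gamma=(\xi-\eta e)(\xi+\eta e')$ commutes with $\beta$. On the two-dimensional eigenspace of $\beta$ for a root $z$ of $f_\gamma$, it has determinant $1$ and trace $2+4d\eta^2(1-z)$. So it is regular semisimple unless $f_\gamma$ vanishes at $z^*:=\xi^2/d\eta^2$. We call $f$ \emph{regular at} $\q\notin V$ if its reduction is separable and does not vanish at $0$, $1$ or $z^*$.

\begin{proposition}\label{pr:random}
There is a constant $c$ with the following property. Let $\q\notin V$ be a place of sufficiently large norm $q$ that splits $M$ and moves $\varphi$. Then there is a set $\cB_\q\subseteq\wh U'$ such that:
\begin{enumerate}
\item $\cB_\q$ has normalized Haar measure at most $\exp(-q)$, and it is left invariant under an open subgroup of index at most $\exp(q^c)$;
\item if $\gamma\in\Gamma\setminus\cB_\q$, and $f=f_\gamma$ is regular at $\q$ and has a root modulo $\q$, then every $\varepsilon\in T_f(K)\cap\wh U$ satisfies $\varepsilon^6\equiv1\pmod\q$.
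\end{enumerate}
\end{proposition}
\begin{proof}
\emph{A finite quotient.} Identify $U_\q$ with $\SL_6(\OO_\q)$ and let $\varpi$ be a uniformizer. Let $\wh U(\q^2)\leq\wh U$ be the kernel of reduction modulo $\q^2$. Consider the elements $k\in\wh M$ lying over the canonical lift of a matrix $1+\varpi^{-1}x$, with $x\in\Mat_6(\OO_\q)$ and $x^2=0$. Since $\q\nmid m$, they satisfy $k^{-1}\wh U(\q^2)k\leq\wh U$. They lie in $q^{O(1)}$ cosets $k\wh U$. Let $N$ be the intersection of the kernels of the homomorphisms $g\mapsto\varphi(k^{-1}gk)$ on $\wh U(\q^2)$. Then $N$ is normal in $\wh U$, of index at most $\exp(q^{O(1)})$. Put $W=C_0N/N$.

The group $\wh U(\q^2)/C_0N$ is a direct power of $F$. Since $\q\nmid|F|$, it is a quotient of $\prod_{\p\neq\q}U_\p$, hence of the topologically finitely generated group $U$. So its order is bounded, and $W$ has index $q^{O(1)}$ in $\wh U/N$.

Call $t\in\wh U/N$ \emph{bad} if the following hold:
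\begin{itemize}
\item its image $\bar t\in\SL_6(\FF_q)$ is regular semisimple, has order at most $(q+1)^3$ and stabilizes a two-dimensional subspace;
\item $t$ commutes with some $h\in\wh U/N$ whose image $\bar h$ is not in $\langle\bar t\,\rangle\mu_6$.
\end{itemize}
Let $\cB_\q$ be the set of $g\in\wh U'$ for which $t_g$ is bad. It is left invariant under $N\cap\theta N\theta^{-1}\cap\wh U'$.

\emph{Proof of (ii).} The element $t_\gamma$ satisfies the first condition, since its reduction lies in a three-dimensional torus. It commutes with $\varepsilon$. Hence $\varepsilon\equiv\zeta t_\gamma^{\,j}$ with $\zeta\in\mu_6$. On each eigenspace of $\beta$, the element $\varepsilon$ is a scalar and $t_\gamma$ has determinant $1$. So $\varepsilon^2\equiv\zeta^2$ and $\varepsilon^6\equiv1$.

\emph{The element $t_g$ is uniformly distributed in its $W$-coset.} Fix $g$ and put $\theta'=g\theta g^{-1}$. For $x\in C_0$, we have $t_{xg}=t_g\cdot\theta'^{-1}x\theta'x^{-1}$. We claim that the last factor is uniformly distributed in $W$ as $x$ varies. If $F$ is abelian, it is a homomorphism in $x$, and it is surjective because $\theta'$ fixes no non-zero character of $W$, by Lemma~\ref{le:nofix}. If $F$ is non-abelian, its coordinate at a factor $\psi$ of $W$ depends only on the coordinates of $x$ at $\psi$ and at $\theta'\psi$, and bijectively on the former. By Lemma~\ref{le:nofix}, the $\theta'$-orbit of $\psi$ is infinite. The system is therefore triangular, and the claim follows.

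It remains to bound the proportion of bad elements in a coset $tW$ that satisfies the first condition. Fix a coset $hW$ with $\bar h\notin\langle\bar t\,\rangle\mu_6$. We show that the proportion of $x\in W$ for which $tx$ commutes with an element of $hW$ is at most $2^{-q^2/4}$. As there are $q^{O(1)}$ cosets $hW$, this gives (i). We may assume that $t$ and $h$ commute. For each such $x$,
\begin{equation}\label{eq:class}
\text{the $W$-conjugacy class of $tx$ is fixed by $h$.}
\end{equation}

\emph{A permutation action.} Modulo $\q^2$, both $t$ and $h$ lie in a maximal torus $\mathcal T$ of $\SL_6$ over $\OO_\q$. It preserves a decomposition $\OO_\q^6=\Lambda_2\oplus\Lambda_4$ into summands of ranks $2$ and $4$. Regard $\Hom(\Lambda_4,\Lambda_2)$ as a unipotent radical, and put
\[ \Xi=\varpi^{-1}\Hom(\Lambda_4,\Lambda_2)/\Hom(\Lambda_4,\Lambda_2)\cong\Mat_{2\times4}(\FF_q). \]
The conjugates $\tilde u\varphi$ with $u\in\Xi$ are well defined. They are distinct, because $\q$ moves $\varphi$ and $U_\q$ is a maximal compact subgroup. The Levi subgroup of $U_\q$ permutes them as it permutes $\Xi$, and its orbits on $\Xi$ are given by the rank.

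For $r=1,2$, let $\Xi_r$ be the set of elements of rank $r$ whose eight coordinates, with respect to an eigenbasis of $\bar t$, are all non-zero. For large $q$ we have $|\Xi_r|\geq(q-1)^5$. The stabilizer in $\mathcal T(\FF_q)$ of each element of $\Xi_r$ is the group of scalars. So $t$ has at least $q^2/2$ cycles on $\Xi_r$, and $h$ permutes these cycles without fixing any. The same holds for the dual of $\Xi$.

Suppose that $F=\FF_p$. For a character $\kappa\colon\Xi\to\bar\FF_p^\times$, put $\varphi_\kappa=\sum_u\kappa(u)^{-1}\tilde u\varphi$. This is non-zero for some $\kappa\neq1$, hence for all $\kappa$ of some rank $r$. These vectors are linearly independent, and the Levi subgroup permutes them. Taking sums over cycles, we see that $h-1$ has rank at least $q^2/4$ on the $t$-invariant characters of $W$. By \eqref{eq:class}, all characters in the image vanish at $x$. This gives the bound.

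Suppose that $F$ is non-abelian, and take $r=1$. If $u$ lies in a cycle of length $j$, then $\tilde u^{-1}t^j\tilde u$ lies in the image of $\wh U$. Since $\varphi$ extends to $\wh U$, the element $(tx)^j$ induces an inner automorphism of the factor $\tilde u\varphi$ of $W$. Its conjugacy class depends only on the $W$-class of $tx$. As $x$ varies, these inner automorphisms, one for each cycle, are independent and uniform. By \eqref{eq:class}, the class at one cycle determines the classes in its whole $h$-orbit. Each class has probability at most $1/2$, and the bound follows again.
\end{proof}

\subsection{A family of cubic polynomials}

\begin{notation}\label{not:F}
Enlarge $V$ so that $4c_K^2\sum_{\p\notin V}\Nm\p^{-2}<1/4$, and so that it contains two further places $\p_1,\p_2$ that split $E$ and $M$. For each $v\in V\cup S$ other than $v_0$, choose a compact set $\Omega_v\subseteq M(K_v)$ of generic elements with non-empty interior. For $v\in V$, we take it open and contained in $U'_v$. We arrange that $f_\gamma$ is irreducible on $\Omega_{\p_1}$ and has exactly one root on $\Omega_{\p_2}$. Choose a product of discs $D_v\subseteq\chi(\Omega_v)$.

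Let $Z$ be large, let $\cQ$ be a set of $\lfloor\sqrt Z\rfloor$ places with norms in $[Z,2Z]$, and let $R\geq\exp(Z)$. From now on, implied constants do not depend on $Z$, $\cQ$ or $R$. Fix a small $\epsilon>0$. Let $\cF$ be the set of polynomials $f$ attached to the points $(\nu_0,\nu_1,\sigma)\in E\times E\times K$ that are integral outside $V$, lie in every $D_v$, and satisfy:
\begin{enumerate}[\rm(a)]
\item $R\leq|\nu_i|\leq2R$ and $|\sigma|\leq\epsilon R$ at $v_0$;
\item $f(0)f(1)$ is squarefree outside $V$, and $f$ is regular at every $\q\in\cQ$;
\item $\OO_\p[x]/(f)$ is a maximal order for all $\p\notin V$;
\item the product of the $\p\notin V$ that are totally ramified in $L$ has norm at most $(\log R)^3$.
\end{enumerate}
\end{notation}

Explicitly,
\begin{equation}\label{eq:f}
f=f_0-\sigma\cdot(x^2-x),\qquad f_0=x^3+\bigl(f(1)-f(0)-1\bigr)x+f(0).
\end{equation}
By (a), at $v_0$ the polynomial $f$ has a root in $(0,1)$, and two non-real roots whose absolute values and imaginary parts are $\asymp R$. So by (c), the discriminant of the field $L$ satisfies $|d_L|\asymp R^6$.

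Write $f(x+\sigma/3)=x^3+Ix+J$. Then $I\neq0$ and $J$ lie in boxes centered at $0$ of volumes $\asymp R^2$ and $\asymp R^3$. Because of the root in $(0,1)$,
\begin{equation}\label{eq:IJ}
\text{each pair $(I,J)$ comes from $O(1)$ polynomials $f$.}
\end{equation}
The statements about $I$ and $J$ do not use (b)--(d).

\begin{proposition}\label{pr:many}
We have $|\cF|\gg R^5/(\log R)^2$.
\end{proposition}
\begin{proof}
We let $\nu_0$ and $\nu_1$ generate, outside $V$, prime ideals of degree one lying over different primes of $K$. By Hecke's equidistribution theorem \cite[Chapter XV]{Lan94}, there are $\gg R^4/(\log R)^2$ such pairs. Each value of $(f(0),f(1))$ arises $O(1)$ times. For each pair, $\sigma$ ranges over a box of volume $\asymp R$.

Let $\p\notin V$ with $\Nm\p\leq R^{1/2}$, so that $\p\nmid f(0)f(1)$. A multiple root $z$ of $f$ modulo $\p$ differs from $0$ and $1$, and by \eqref{eq:f} it is a root of the monic quartic $(x^2-x)f_0'-(2x-1)f_0$. So $f$ is inseparable modulo $\p$ for at most $4$ classes of $\sigma$ modulo $\p$. By Dedekind's criterion, (c) fails at $\p$ only if moreover $\p^2\mid f(z)$, a condition independent of the lift of $z$. This happens for at most $4$ classes of $\sigma$ modulo $\p^2$. Similarly, $f$ fails to be regular at $\q\in\cQ$ for at most $5$ classes modulo $\q$. By the choice of $V$, and since $\sum_{\q\in\cQ}\Nm\q^{-1}\leq Z^{-1/2}$, at least half of the $\sigma$ survive these conditions.

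By \eqref{eq:IJ}, it now suffices to show that the remaining conditions exclude $O(R^5/(\log R)^3)$ pairs $(I,J)$. If (c) fails at $\p$, then $\p^2$ divides $\Delta=4I^3+27J^2\neq0$. Put $P=\Nm\p$. If $\p\nmid I$, then $J$ lies in at most two classes modulo $\p^2$. If $\p\mid I$, then $\p\mid J$ and $P\ll R^2$. This leaves $O(R^5/P^2+R^2)$ pairs, so the primes with $R^{1/2}<P\leq R^{5/2}$ exclude $O(R^{9/2})$ pairs.

If $P>R^{5/2}$, then $\Delta\p^{-2}$ has norm $O(R)$, so there are $O(R)$ possibilities for the algebra $K(\sqrt{3\Delta})$. Its element $9J+\sqrt{3\Delta}$ has norm $-12I^3$, bounded denominator and height $R^{O(1)}$. Given $I$ and the algebra, the divisor bound and the unit theorem leave $R^{o(1)}$ such elements. So these primes exclude $R^{3+o(1)}$ pairs.

Finally, the primes in (d) divide both $I$ and $J$. An ideal $\mathfrak n$ divides both for $O(R^5/\Nm\mathfrak n^2)$ pairs. Summing over $\Nm\mathfrak n>(\log R)^3$ completes the proof.
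\end{proof}

\begin{proposition}\label{pr:mass}
Put $s=\sqrt R$. There are a compact set $\Omega\subseteq M(K_\infty)$ and a constant $c'$, independent of $Z$, $\cQ$ and $R$, with the following property. For every $f\in\cF$, there are $\gg R^3/(\log R)^{c'}$ elements $\gamma\in\Gamma\cap\Omega a_s\Omega$ with $f_\gamma=f$ and $\gamma\in\Omega_\p$ for all $\p\in V$.
\end{proposition}
\begin{proof}
Let $\mathcal Y$ be the fiber of $\chi$ over a point defining $f$, and put $T=T_f$. By the conditions at $\p_1$ and $\p_2$, the polynomial $f$ has Galois group $S_3$ over each factor of $K'$. There, the character module $\Lambda$ of $T$ is $\mathbb Z^3/\mathbb Z$. It has no invariants, and $H^1(S_3,\Lambda)$ is the kernel of $H^2(S_3,\mathbb Z)\to H^2(S_2,\mathbb Z)$, which is $0$. So $H^1(K,\Lambda)=0$ by inflation and restriction.

By Lemma~\ref{le:inv}, there is a point $\gamma_\infty\in\mathcal Y(K_\infty)$ with components in $\Omega_0a_s\Omega_0$ and in the $\Omega_v$. By the same lemma and Theorem~\ref{th:hom}\ref{hom:tor}, there is a $\gamma\in\mathcal Y(K)$ that is integral outside $V$, lies in $\Omega_\p$ for $\p\in V$, and equals $h_0\gamma_\infty$ at infinity for some $h_0\in\mathbf H(K_\infty)$. Identify $T$ with the stabilizer of $\gamma$.

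Fix a compact open subgroup $\mathbf U\leq\mathbf H(\A_S)$ that preserves $\prod_{\p\in V}\Omega_\p\times\prod_{\p\notin V}M(\OO_\p)$. Since $\mathbf H$ is anisotropic and has strong approximation, $\mathbf H(\A)=\mathbf H(K)\,\Omega_1\mathbf U$ for a fixed compact $\Omega_1\subseteq\mathbf H(K_\infty)$. For $x\in T(\A)$, write $xh_0=h\omega u$ accordingly. Then $h^{-1}\gamma\in\mathcal Y(K)$ equals $\omega\gamma_\infty$ at infinity and $u\gamma$ at the finite places. So it is an element of the required kind.

If $x$ and $x'$ give the same element, then modulo $T(K)$, the quotient $x^{-1}x'$ lies in $T(\A)\cap h_0\Omega_1^{-1}\Omega_1\mathbf Uh_0^{-1}$. The elements of this set have bounded eigenvalues at infinity, and they lie in the maximal compact subgroup at each finite place. Normalize the Haar measure on $T(\A)$ so that these compact subgroups have volume $1$, using a fixed measure for each type of archimedean torus. Then the set has volume $O(1)$, and we obtain $\gg\vol(T(K)\backslash T(\A))$ elements.

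Now $T$ is the kernel of the norm map from the unitary torus of $L\otimes K'$ over $L$ to that of $K'$ over $K$. On maximal compact subgroups at $\p\notin V$, this map is onto unless $\p$ is totally ramified in $L$, and then its cokernel has order at most $3$. At $\p\in V$ the cokernel is bounded. Tamagawa numbers of tori of bounded dimension are bounded above and below \cite{Ono63}. So (d) and the class number formula give
\[ \vol(T(K)\backslash T(\A))\gg(\log R)^{-3}\,|d_L|^{1/2}\,\varrho , \]
where $\varrho$ is the residue of $\zeta_L$ at $1$ if $K'$ is split, and the quotient of the residues of $\zeta_{LK'}$ and $\zeta_L$ otherwise. These residues are at most $(\log R)^{O(1)}$. They are $\gg1/\log R$ by Stark's theorem \cite{Sta74}: an exceptional zero comes from a subfield quadratic over $\mathbb Q$, and all such subfields lie in the fixed field $K$ or $K'$. As $|d_L|\asymp R^6$, we are done.
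\end{proof}

\subsection{Square classes}

We use the description of square classes in cubic fields by pairs of ternary quadratic forms, as in the work of Bhargava \cite{Bha04,Bha05}. Only a rough upper bound is needed.

\begin{definition}
We call $f\in\cF$ \emph{exceptional} if there is a $\delta\in L^\times\setminus K^\times L^{\times2}$ that has even valuation at all primes not above $V$, and is a square in $L\otimes K_\q$ for all $\q\in\cQ$.
\end{definition}

\begin{proposition}\label{pr:selmer}
The number of exceptional $f$ is $\ll R^5(\log R)(4/5)^{|\cQ|}$.
\end{proposition}
\begin{proof}
Let $z$ be the class of $x$ in $L$, and define quadratic forms on $L$ by
\[ Q(u)=\Tr_{L/K}\bigl(\delta u^2/f'(z)\bigr),\qquad Q'(u)=\Tr_{L/K}\bigl(z\delta u^2/f'(z)\bigr). \]
Both vanish at $u$ if and only if $\delta u^2$ is a scalar. So they have no non-trivial common zero over $K$, but they have one over $K_\q$ for each $\q\in\cQ$. Their Gram matrices determine $f=\det(x-Q^{-1}Q')$.

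Choose a fractional ideal $\mathfrak a$ of $L$ such that $\delta\mathfrak a^2$ is a squarefree product of primes above $V$. By (c), the form $Q$ on $\mathfrak a$ is unimodular outside $V$. At $V$, its denominators and discriminant are bounded. For archimedean $v$, put $\|u\|_v^2=\sum_\iota|\iota(\delta u^2/f'(z))|$, where $\iota$ runs over the three embeddings of $L$ extending an embedding that defines $v$. Then $Q$ has a unitary Gram matrix in every orthonormal basis. Multiplication by $z$ has norm $O(R)$ at $v_0$ and $O(1)$ at the other archimedean places.

By reduction theory, $L$ has a $K$-basis $b_1,b_2,b_3$ whose $\OO$-span is commensurable with $\mathfrak a$ with bounded indices, and which is almost orthogonal with $\|b_i\|_v\asymp\lambda_i$ for all archimedean $v$. Here $\lambda_1\leq\lambda_2\leq\lambda_3$. The entries of the two Gram matrices lie in a fixed fractional ideal, and
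\begin{equation}\label{eq:bounds}
|Q_{ij}|_v\ll\lambda_i\lambda_j,\qquad |Q'_{ij}|_{v_0}\ll R\lambda_i\lambda_j,\qquad |Q'_{ij}|_v\ll\lambda_i\lambda_j\quad(v\neq v_0).
\end{equation}
The product formula for $\det Q$ gives $\lambda_1\lambda_2\lambda_3\asymp1$. Since $Q$ is non-singular, $\lambda_1\lambda_3\gg1$ and $\lambda_2\gg1$. So we may take $(\lambda_1,\lambda_2,\lambda_3)=(\lambda^{-1},1,\lambda)$ with $\lambda\geq1$ a power of $2$.

If $\lambda$ is bounded, then $Q$ lies in a fixed finite set. If $\lambda$ is large, then $Q_{11}=Q_{12}=0$, while $Q_{13}$ and $Q_{22}$ are non-zero and bounded. Adding $\OO$-multiples of $b_1$ to $b_2$ and $b_3$, we make $Q_{23}$ and $Q_{33}$ bounded as well, while keeping \eqref{eq:bounds}. So $Q$ again lies in a fixed finite set. In this case $Q'_{11}\neq0$, whence $\lambda^{2[K:\mathbb Q]}\ll R$. Thus there are $O(\log R)$ possibilities for $(Q,\lambda)$.

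Fix one of them. The six entries of $Q'$ lie in boxes whose volumes have product $\asymp R^6$. All of these volumes are $\gg R^{1/2}\geq\prod_{\q\in\cQ}\Nm\q$, except possibly that for $Q'_{11}$ when $\lambda$ is large. Modulo $\q\in\cQ$, restriction to the smooth conic $Q=0$ maps ternary quadratic forms linearly onto binary quartic forms. The image of $Q'$ must have a zero in $\mathbb P^1(\FF_q)$. There are $(q^4-q^2)/4$ irreducible monic quartics. So the proportion of forms with a zero is at most $4/5$, and this remains true if we prescribe a non-zero value at one point.

For bounded $\lambda$, this leaves $O(R^6(4/5)^{|\cQ|})$ matrices $Q'$. For large $\lambda$, the point $b_1$ lies on the conic. We first fix $Q'_{11}$, losing a factor $5/4$ for each $\q\in\cQ$ that divides it. The total loss, on average over the non-zero elements of the box, is $\ll\prod_{\q\in\cQ}(1+1/(4\Nm\q))\ll1$. So the same bound holds.

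Finally, let $b\in\OO$ with $|b|_{v_0}\leq R$ and $|b|_v\leq1$ at the other archimedean places. There are $\gg R$ such $b$. The pair $(Q,Q'+bQ)$ also satisfies \eqref{eq:bounds} and has the same common zeros, so it is among the pairs just counted. It determines $f(x-b)$. By \eqref{eq:IJ}, each such polynomial arises from $O(1)$ pairs $(f,b)$. Dividing our count by $R$ gives the result.
\end{proof}

\subsection{Conclusion}

The last ingredient is the counting method of Eskin and McMullen \cite{EM93}. Property (T) makes it uniform over all subgroups of finite index, congruence or not.

\begin{lemma}\label{le:mix}
There is a $\kappa>0$ such that for every finite index subgroup $\Gamma'\leq\Gamma$ and every $\gamma_0\in\Gamma$,
\[ |\Gamma'\gamma_0\cap\Omega a_s\Omega|\ll R^8\bigl([\Gamma:\Gamma']^{-1}+R^{-\kappa}\bigr). \]
\end{lemma}
\begin{proof}
We may assume that $\Omega$ is a symmetric neighborhood of $1$. Let $\psi\geq0$ be a smooth compactly supported function on $M(K_\infty)$ that equals $1$ on $\Omega^2$. For $\gamma\in\Omega a_s\Omega$, we have
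\[ \int\psi(\gamma^{-1}ga_s)\,\psi(g)\,dg\geq\vol(\Omega\cap a_s\Omega a_s^{-1})\gg s^{-16}=R^{-8}. \]
The sum of these integrals over $\gamma\in\Gamma'\gamma_0$ is a matrix coefficient at $a_s$ of two periodizations of $\psi$ in $L^2(\Gamma'\backslash M(K_\infty))$. Their Sobolev norms are bounded independently of $\Gamma'$ and $\gamma_0$, since $\Gamma$ is discrete.

By strong approximation and the connectedness of $M(K_\infty)$, the only $M(K_{v_0})$-invariant vectors are the constants. They contribute $O([\Gamma:\Gamma']^{-1})$. The group $\SL_3(\HH)$ has real rank $2$, so its matrix coefficients decay at a rate that is uniform over all unitary representations without invariant vectors \cite{Cow79,Oh02}. The remaining contribution is therefore $O(R^{-\kappa})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:B}]
For $f\in\cF$, let $\mathcal U_f$ be the group of elements of $T_f(K)$ that are units at all finite places. It is finitely generated. It is infinite, because $T_f$ is $K$-anisotropic and $T_f(K_{v_0})\cong\CC^\times$. Choose $\varepsilon\in\mathcal U_f\setminus\mathcal U_f^2$ of infinite order, and put
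\[ \delta=(1+\varepsilon)\tau(1+\varepsilon)=(1+\varepsilon)^2/\varepsilon\in L^\times . \]
This element has even valuations outside $V$. The norm of $1+\varepsilon$ to $K'$ is $\tau$-symmetric, so $\Nm_{L/K}(\delta)$ is a square. Hence $\delta\in K^\times L^{\times2}$ would imply $\delta\in L^{\times2}$. One of $\pm(1+\varepsilon)/\sqrt\delta$ would then be a square root of $\varepsilon$ in $\mathcal U_f$. So $\delta\notin K^\times L^{\times2}$.

Let $\gamma$ be one of the elements of Proposition~\ref{pr:mass}, and embed $T_f$ in $M$ by means of $\gamma$. By (c), we have $\varepsilon\in M(\OO_\p)$ for $\p\notin V$. For $\p\in V$, the element $\gamma$ lies in the compact set $\Omega_\p$ of generic elements. So the maximal order of $L\otimes K'\otimes K_\p$ stays in a bounded subset of $B\otimes K_\p$, and a bounded power of $\varepsilon$ lies in $U_\p$. Since $\wh U$ has index $m$ in $\pi^{-1}(U)$, there is a $k\geq1$ with $\varepsilon^k\in\wh U$, independent of $\gamma$, $f$, $Z$, $\cQ$ and $R$.

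Let $K_1/K$ be a finite Galois extension that splits $M$ and contains the $12k$-th roots of unity. By Proposition~\ref{pr:move}, there are arbitrarily large $Z$ for which $\cQ$ can be chosen among the places that split completely in $K_1$ and move $\varphi$. Indeed, otherwise these places would have density $0$. Put $R=\exp(Z^{c+1})$, with $c\geq1$ as in Proposition~\ref{pr:random}, and let $\cB=\bigcup_{\q\in\cQ}\cB_\q$.

Suppose that $\gamma\notin\cB$, and let $\q\in\cQ$. If $f$ has a root modulo $\q$, then $\varepsilon^{6k}\equiv1\pmod\q$ by Proposition~\ref{pr:random}. Since $12k\mid q-1$ and $\q$ splits in $K'$, it follows that $\delta$ is a square in $L\otimes K_\q$. If $f$ is irreducible modulo $\q$, the same holds because $\delta$ has square norm. So $f$ is exceptional.

Now $\log R$ is a fixed power of $Z$, while $|\cQ|=\lfloor\sqrt Z\rfloor$. So by Propositions~\ref{pr:many} and~\ref{pr:selmer}, at least half of the $f\in\cF$ are not exceptional when $Z$ is large. All elements $\gamma$ attached to these $f$ lie in $\cB$. By Proposition~\ref{pr:mass},
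\[ |\Gamma\cap\cB\cap\Omega a_s\Omega|\gg R^8Z^{-(c+1)(c'+2)}. \]
On the other hand, $\cB$ has measure at most $\sqrt Z\exp(-Z)$. It is left invariant under an open subgroup of index at most $\exp(\sqrt Z(2Z)^c)\leq R^{\kappa/2}$. As $\Gamma$ is dense in $\wh U'$, Lemma~\ref{le:mix} gives
\[ |\Gamma\cap\cB\cap\Omega a_s\Omega|\ll R^8\bigl(\sqrt Z\exp(-Z)+R^{-\kappa/2}\bigr). \]
For large $Z$ the two estimates are incompatible. So Assumption~\ref{ass:contra} is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:C}]
We have $\rk_SG\geq2$, so by Theorem~\ref{th:known}\ref{kn:old} we may assume that $G$ is $K$-anisotropic. By Propositions~\ref{pr:qs}--\ref{pr:fin}, we may also assume that $G$ is $E_{6(-26)}$ at a real place $v_0$. Let $E$ be totally imaginary, and split at the finitely many finite places where $G$ is not quasi-split.

We check that every $M_y$ satisfies the hypotheses of Theorem~\ref{main:B}. Condition (ii) is Proposition~\ref{pr:descent}\ref{de:e}. By \eqref{eq:27}, the Brauer class of $B$ differs from a Tits algebra of $G$ by the quaternion algebra of $A_y$. At $v_0$, the group $G$ is inner and has no parabolic subgroup of type $\alpha_2$. So $A_y$ is compact there, and $M_y(K_{v_0})\cong\SL_3(\HH)$. At a finite place where $G$ is quasi-split, $B$ has exponent at most $2$, so $M_y$ is isotropic. At the other finite places $E$ splits, and $M_y$ is isotropic over $E$.

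Thus $C^S(M_y)$ is central. Since $H_\ell\leq M_y$ and $H_\ell(K_{v_0})\cong\SL_3(\CC)$, all flags are good for $(M,H)$. By Proposition~\ref{pr:crit}, $C^S(G)$ is central.

The remaining statements follow from Theorem~\ref{th:known}\ref{kn:meta}. Indeed, $K$ has a real place if $G$ is anisotropic, and the three real forms in the statement are not topologically simply connected.
\end{proof}

\begin{remark}
The anisotropic triality forms of type $D_4$ also have an extremal geometry with lines over a quadratic extension. In that case $H_\ell$ is replaced by a torus, which does not have strong approximation. We make no claim about these groups.
\end{remark}

\appendix
\section{Table}

Table~\ref{ta:cases} lists the isotropic local forms of $E_6$ at a place $v_0\in S$, together with the subgroups used in Proposition~\ref{pr:crit}. The row ${}^1E_{6,2}^{16}$ is needed only when $G(K_\infty)$ is compact.

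\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|l}
$G$ at $v_0$ & rank & $E$ at $v_0$ & $(X_y,Y_\ell)$ & reason for compatibility\\
\hline
split or quasi-split & $6$ or $4$ & split & $(A_y,H_\ell)$ & they commute\\
$E_{6(-14)}$ & $2$ & $\CC$ & $(A_y,H_\ell)$ & they commute\\
${}^1E_{6,2}^{16}$, $v_0$ finite & $2$ & split & $(A_y,\Sigma_\ell)$ & they lie in a $G_2$\\
$E_{6(-26)}$ & $2$ & $\CC$ & $(M_y,H_\ell)$ & Theorem~\ref{main:B}
\end{tabular}
\medskip
\caption{The isotropic local forms of type $E_6$}\label{ta:cases}
\end{table}

\end{document}
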